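\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,mathtools,amsthm}
\usepackage{mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{subsection}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_{\rm m}}
\newcommand{\aaaa}{{\mathbb A}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\Hh}{{\mathscr H}}
\newcommand{\HH}{{\bf H}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\tb}{\overline{\theta}}

\title[Twistor structure of a Stein manifold]{Twistor structure on the middle cohomology of a Stein manifold}
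\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Affine variety, Biholomorphism, Correspondence, Density property, Harmonic bundle,
Hodge structure, Intermediate Jacobian, Stein manifold, Torelli theorem, Twistor structure}

\subjclass[2020]{Primary 14C30; Secondary 14C34, 14R10, 32J25, 32Q28}

\begin{document}

\begin{abstract}
Let $X$ be a Stein manifold of dimension $n$ carrying a harmonic bundle. We attach to its compactly
supported cohomology of degree $n$ a canonical twistor structure, using no compactification and no
condition at infinity. For constant coefficients on a smooth affine variety it is Deligne's pure Hodge
structure $W_nH^n(X)$. This Hodge structure is therefore an invariant of the underlying complex
manifold. It is respected by all proper holomorphic maps and correspondences, and the invariance extends
to the intersection cohomology of singular affine varieties. Torelli theorems for affine varieties up to
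biholomorphism follow.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected complex manifold of dimension $n$, and let
$\Ee=(E,\partial,\db,\theta,\tb,h)$ be a harmonic bundle on $X$. For $\lambda\in\Gm=\cc^{\ast}$ the
connection
$$
D^{\lambda}=\partial+\db+\lambda^{-1}\theta+\lambda\tb
$$
is flat. Denote its local system by $\Ll^{\lambda}$. When $X$ is compact K\"ahler, the cohomology groups of
all the $\Ll^{\lambda}$ are computed by a single space of harmonic forms, and this is their
{\em twistor structure} \cite{twistor}. For the trivial bundle it amounts to the Hodge decomposition.

For an open algebraic variety the theory goes through a compactification $\Xb$, both for Deligne's mixed
Hodge structures \cite{Deligne} and for tame harmonic bundles \cite{Sabbah,Mochizuki}. In
\cite{opencurve}, Simpson uses $\Xb$ to build the twistor space of local systems on an open curve, and finds
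a mixed twistor structure with weights $0,1,2$ along each preferred section. The piece of weight $1$ carries
the hyperk\"ahler metric. At a general $\lambda$ it is the {\em interior cohomology}, the image of $H^1_c$ in
$H^1$, of the local system of endomorphisms. One doesn't need $\Xb$ to describe this piece, because the $L^2$
norm of a $1$-form on a Riemann surface is conformally invariant.

In higher dimensions the dependence on $\Xb$ is a real issue, since one complex manifold can carry many
algebraic structures. The twistor space is itself glued together along a biholomorphism which isn't
algebraic, the Riemann-Hilbert correspondence. In rank $1$ over an elliptic curve this is Serre's example
\cite[VI.3]{Hartshorne}, and it changes even the weights. We'll see in subsection \ref{limits} that there are
biholomorphic affine threefolds whose $H^1$ are the Hodge structures of two arbitrary elliptic curves. One
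would like to know what part of the Hodge theory of an open variety, if any, belongs to the complex
manifold.

The classical answer is that $L^2$ holomorphic $n$-forms do \cite{Kobayashi}, along with their pluricanonical
analogues \cite{Sakai}. They give the last step of the Hodge filtration, which for $n\leq 2$ determines the
Hodge structure on $W_nH^n$. They say nothing about the intermediate Jacobian of a rationally connected
threefold. Many such affine varieties have infinite-dimensional groups of transcendental automorphisms, and
it is hard to tell them apart as complex manifolds; see \cite[\S 11]{FK} and \cite{Gorai}. The symplectic
structure of a Stein manifold \cite{EliashbergGromov} is a biholomorphic invariant, but it is insensitive to
Stein deformations.

Our purpose is to show that the conformal invariance seen on curves persists in every dimension, for the
middle cohomology of a Stein manifold. Call a K\"ahler form {\em admissible} if it is complete and equal to
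$dd^c\rho$ for a smooth exhaustion function $\rho$.

\begin{theorem}
\label{maintwistor}
Let $\Ee$ be any harmonic bundle on a Stein manifold $X$ of dimension $n$. An admissible metric gives, by
orthogonal projection, maps $p_{\lambda}$ from the groups $H^n_c(X,\Ll^{\lambda})$ to one space of $L^2$
harmonic forms. All the inner products $\langle p_{\lambda}a,p_{\mu}b\rangle$ are independent of the metric.
The closed span $\HH(X,\Ee)$ of the images, together with the maps $p_{\lambda}$, thus depends only on
$\Ee$ and the complex manifold $X$.

If $X$ is a smooth affine variety and $\Ee$ is trivial of rank $1$, then $\HH(X,\Ee)$ is
$W_nH^n(X,\cc)$ with Deligne's Hodge decomposition and its Hodge metric.
\end{theorem}

Two admissible metrics are usually far from quasi-isometric, and their full spaces of harmonic forms need not
be comparable. The next theorem is the main consequence. For smooth affine $X$ the group $W_nH^n(X)$ is the
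interior cohomology $H^n_!(X)$, polarized by the intersection form.

\begin{theorem}
\label{mainhodge}
Let $X$ and $X'$ be irreducible affine varieties of dimension $n$.
\begin{enumerate}
\item Suppose they are smooth. Every closed analytic subset $\Gamma\subset X\times X'$ of pure dimension $n$
that is proper over both factors induces a morphism of Hodge structures $W_nH^n(X')\rightarrow W_nH^n(X)$.
In particular every proper holomorphic map does so, and a biholomorphism induces an isomorphism of polarized
integral Hodge structures.
\item With arbitrary singularities, a biholomorphism $X\cong X'$ respects the Hodge structures on the images
of $IH^n_c$ in $IH^n$.
\end{enumerate}
\end{theorem}

No growth condition is imposed on the maps, and no hyperbolicity on the varieties. Theorem \ref{semiproj}
is a version in all degrees for polarized varieties that are projective over an affine one. Torelli theorems
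for projective varieties now turn into statements about their affine open subsets.

\begin{corollary}
\label{maintorelli}
\leavevmode
\begin{enumerate}
\item A smooth cubic threefold or fourfold is determined by the complex manifold obtained by removing a smooth
hyperplane section.
\item For a cubic threefold, this manifold is not biholomorphic to any rational affine variety.
\item If $P(x,y)=0$ is a smooth irreducible curve, its smooth compactification is determined by the complex
manifold $\{uv=P(x,y)\}\subset\cc^4$.
\end{enumerate}
\end{corollary}

The idea of the proof is as follows. On a given compact set, a small multiple of any plurisubharmonic function
can be glued into any plurisubharmonic exhaustion. Such a change of the potential leaves Hodge norms
unchanged, and in the middle degree the small multiple is invisible.

The tools are standard. They are the K\"ahler identities for harmonic bundles \cite{hbls}, Hodge theory on
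complete manifolds \cite{Demailly,Gromov}, and the regularized maximum, which is used in a related way to
extend K\"ahler forms in \cite{DuvalSibony}. The relation between interior cohomology and $L^2$ harmonic forms
goes back to \cite{Anderson}. We obtain nothing about the weights greater than $n$ in $H^n(X)$, which for a
curve correspond to the weight $2$ piece of \cite{opencurve}.

\section{Three ingredients}

We'll be dealing with harmonic forms, with potentials, and with the interior cohomology of algebraic
varieties. Forms and plurisubharmonic (psh) functions are smooth unless they arise as $L^2$ limits, and
$dd^c=i\partial\db$. The following fact is used repeatedly: {\em on a manifold of complex dimension $n$, the
$L^2$ norm of an $n$-form doesn't change when the metric is multiplied by a positive constant.}

\subsection{Harmonic forms}
\label{harmforms}

Let $\Ee$ be a harmonic bundle on a complex manifold $Y$ of dimension $n$. Thus $\partial+\db$ is a unitary
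connection, $\theta$ is an ${\rm End}(E)$-valued $(1,0)$-form with adjoint $\tb$, and the operators
$$
D_{\lambda}:=\db+\theta+\lambda(\partial+\tb)
$$
have square zero. For $\lambda\neq 0$, multiplication of $(p,q)$-forms by $\lambda^p$ takes $D^{\lambda}$ to
$D_{\lambda}$. We use it to identify $H^k_c(Y,\Ll^{\lambda})$ with the cohomology of $D_{\lambda}$ on compactly
supported forms.

Give $Y$ a complete K\"ahler form $\omega$. By the K\"ahler identities \cite[\S 2]{hbls}, the Laplacian of
$D_{\lambda}$ is $(1+|\lambda|^2)\Delta$ for an operator $\Delta$ that is independent of $\lambda$ and commutes
with $\omega\wedge{}$ and its adjoint. Let $\Hh$ be the space of $L^2$ forms killed by $\Delta$, and let $\Pi$
be the orthogonal projection onto it. Let $B_{\lambda}$ be the $L^2$ closure of the forms
$D_{\lambda}\gamma$ with $\gamma$ compactly supported.

\begin{lemma}
\label{hodgetheory}
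Elements of $\Hh$ are killed by every $D_{\lambda}$, and $\Pi$ vanishes on every $B_{\lambda}$. If $\alpha$ is
$L^2$ and $D_{\lambda}\alpha=0$ then $\alpha-\Pi\alpha\in B_{\lambda}$. The projection $\Pi$ commutes with
$\omega\wedge{}$ and with the Lefschetz decomposition.
\end{lemma}
\begin{proof}
Completeness gives cutoff functions $\chi$ tending to $1$ with $\sup|d\chi|\rightarrow 0$. The commutator of
$D_{\lambda}$ with $\chi$ doesn't involve $\theta$. For $\alpha\in\Hh$, integration by parts in
$\langle\Delta\alpha,\chi^2\alpha\rangle=0$ therefore gives
$$
\|\chi D_{\lambda}\alpha\|+\|\chi D_{\lambda}^{\ast}\alpha\|\leq C_{\lambda}\sup|d\chi|\,\|\alpha\|,
$$
whatever the growth of $\theta$. Hence $\Hh$ is the common kernel of $D_{\lambda}$ and $D_{\lambda}^{\ast}$ in
$L^2$. It follows that $L^2$ is the orthogonal sum of $\Hh$, of $B_{\lambda}$, and of the closure of the forms
$D_{\lambda}^{\ast}\gamma$ with $\gamma$ compactly supported. A closed form is orthogonal to the third summand.
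Finally, $\omega\wedge{}$ and its adjoint are bounded operators preserving $\Hh$.
\end{proof}

Write $\{\alpha,\beta\}$ for the sesquilinear wedge product defined by $h$, and $C$ for multiplication of
$(p,q)$-forms by $i^{p-q}$. On $n$-forms put
$$
Q(\alpha,\beta):=(-1)^{n(n-1)/2}\int_Y\{C\alpha,\beta\}.
$$
This pairing is continuous on $L^2$ and doesn't involve the metric. Let $\alpha=\sum\alpha_r$ be the Lefschetz
decomposition, so $\alpha_r$ is $\omega^r$ times a primitive form of degree $n-2r$. The pointwise
Hodge-Riemann relations say that
\begin{equation}
\label{hodgeriemann}
\|\alpha\|^2=\sum_r(-1)^rQ(\alpha_r,\alpha_r).
\end{equation}

We have $CD_1=i(\partial+\theta-\db-\tb)C$, and for $\xi$ of degree $k$,
$$
(\partial-\db)\{\xi,\beta\}=\{(\partial+\theta-\db-\tb)\xi,\beta\}+(-1)^k\{\xi,D_{-1}\beta\}.
$$
Stokes' formula and continuity now show, for $L^2$ forms, that
\begin{equation}
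\label{stokes}
Q(B_1,\beta)=0\ \mbox{ if } D_{-1}\beta=0,\qquad Q(\alpha,B_{-1})=0\ \mbox{ if } D_1\alpha=0.
\end{equation}

\subsection{Potentials}

Let $M(s,t)$ be a regularized maximum \cite[I.5.18]{Demailly}, equal to $\max(s,t)$ when $|s-t|\geq 1/2$. If
$\omega+dd^cu$ and $\omega+dd^cv$ are positive (resp.\ semipositive) then so is $\omega+dd^cM(u,v)$.

\begin{lemma}
\label{glue}
Suppose $\rho$ is psh on $Y$ with $\{\rho\leq 3\}$ compact, and $\varphi$ is psh on a neighborhood of
$\{\rho\leq 3\}$. There are $\delta>0$ and a psh function $\psi$ on $Y$ such that $\psi-\rho$ has compact support
and $dd^c\psi=\delta\,dd^c\varphi$ on $\{\rho<0\}$. If $\rho$ and $\varphi$ are strictly psh, so is $\psi$.
\end{lemma}
\begin{proof}
Choose $\delta$ with $|\delta\varphi|\leq 1/2$ on $\{\rho\leq 3\}$. There, $M(\rho,1+\delta\varphi)$ is equal to
$1+\delta\varphi$ where $\rho<0$ and to $\rho$ where $\rho\geq 2$. Extend it by $\rho$.
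\end{proof}

Every Stein manifold has admissible metrics. Indeed, a strictly psh exhaustion can be composed with an
increasing convex function whose second derivative is eventually at least $1$, and this may be done without
changing it on a given sublevel set. We'll also need to pull back metrics by ramified maps.

\begin{lemma}
\label{degenerate}
Let $g:(Y,\widetilde{\omega})\rightarrow(X,\omega)$ be a holomorphic map between K\"ahler manifolds of dimension
$n$ that is a local isomorphism almost everywhere. Let $\alpha$ be an $n$-form on $X$, possibly with values in a
hermitian bundle, such that $g^{\ast}\alpha$ has compact support. For any $\delta>0$,
$$
\lim_{\epsilon\rightarrow 0}\|g^{\ast}\alpha\|^2_{\delta g^{\ast}\omega+\epsilon\widetilde{\omega}}
=\int_Yg^{\ast}\left(|\alpha|^2_{\omega}\,\omega^n/n!\right).
$$
\end{lemma}
\begin{proof}
The integrands converge wherever $g$ is a local isomorphism, the constant $\delta$ dropping out. The metrics
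dominate $\delta g^{\ast}\omega$, so the pointwise norms of $g^{\ast}\alpha$ are bounded independently of
$\epsilon$. The volume forms are bounded too, and dominated convergence applies.
\end{proof}

\subsection{Interior cohomology}
\label{interior}

For a smooth connected variety $X$ of dimension $n$, let $H^k_!(X)$ be the image of $H^k_c(X,\qq)$ in
$H^k(X,\qq)$. Its integral structure is the image of $H^k_c(X,\zz)$. If $\Xb$ is a smooth projective
compactification, the maps
$$
H^k_c(X)\rightarrow H^k(\Xb)\rightarrow H^k(X)
$$
are morphisms of mixed Hodge structures, and the image of the second is $W_kH^k(X)$ \cite{Deligne}. The image
$I^k$ of the first is therefore a Hodge substructure, and $H^k_!(X)$ is a quotient of it. Poincar\'e duality
induces a perfect pairing of Hodge structures between $H^k_!(X)$ and $H^{2n-k}_!(X)$.

\begin{hypothesis}
\label{hypproj}
The smooth variety $X$ has a projective morphism $z:X\rightarrow\aaaa^N$, and $L$ is an algebraic line bundle
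that is ample relative to $z$.
\end{hypothesis}

In this situation, embed $X$ in $\aaaa^N\times\pp^m$ by a power of $L$, take the closure in
$\pp^N\times\pp^m$, and resolve by blowing up centers at infinity. We get a smooth $\Xb$ with normal crossing
boundary and with the following two properties:
\begin{itemize}
\item some power of $L$ extends to an ample line bundle on $\Xb$, and we let $\kappa$ be a positive curvature
form of this extension;
\item the function $\log(1+|z|^2)$ is a psh exhaustion of $X$ whose $dd^c$ extends to a smooth semipositive form
on $\Xb$.
\end{itemize}
For $a\in H^k_c(X,\cc)$, let $h_a$ be the $\kappa$-harmonic form on $\Xb$ representing the image of $a$.

\begin{lemma}
\label{cutoff}
There are closed forms $\alpha_j$, compactly supported in $X$ and representing $a$, that converge to $h_a$ in
$L^2(\Xb,\kappa)$.
\end{lemma}
\begin{proof}
Choose one representative $\alpha$ and write $h_a=\alpha+d\gamma$ on $\Xb$. Let $s$ be a section defining the
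boundary, with $|s|<e^{-1}$. The differential of $w=\log(-\log|s|)$ is $L^2$. Take a function $\chi$ equal to $1$
near $0$ and vanishing on $[1,\infty)$, and put $\chi_j=\chi(w/j)$. Then $\chi_j$ has compact support in $X$,
tends to $1$ boundedly, and $\|d\chi_j\|\rightarrow 0$. The forms $\alpha_j=\alpha+d(\chi_j\gamma)$ have the
required properties.
\end{proof}

When $X$ is affine we take $L$ to be trivial and $m=0$. The ample bundle on $\Xb$ is then given by an effective
divisor whose support is the whole boundary, so
$$
\kappa|_X=dd^c\varphi\quad\mbox{for an exhaustion function }\varphi .
$$
It follows that $[\kappa]$ kills $I^n$. Thus $I^n$ is primitive, the intersection form polarizes it, and it
injects into $H^n(X)$. The two maps displayed above are dual to each other for $k=n$, so they have the same
rank. We conclude that $I^n\cong H^n_!(X)=W_nH^n(X)$.

\section{The change of metric}

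\subsection{Changes within a compact set}

On a compact K\"ahler manifold the Hodge norm depends only on the K\"ahler class. Here is the corresponding
statement for complete manifolds and harmonic bundles. An index $i$ on $\Hh$, $\Pi$ or a norm refers to the
metric $\omega_i$.

\begin{proposition}
\label{compactchange}
Let $\omega_0,\omega_1$ be complete K\"ahler forms on $Y$ with $\omega_1-\omega_0=dd^cu$, where $u$ has compact
support. The restriction $T:\Hh_0\rightarrow\Hh_1$ of $\Pi_1$ is an isomorphism, and it is isometric in degree
$n$. If $\alpha$ is $L^2$ and is killed by some $D_{\lambda}$, then $T\Pi_0\alpha=\Pi_1\alpha$.
\end{proposition}
\begin{proof}
The two $L^2$ norms are equivalent, so the spaces $B_{\lambda}$ are the same for both metrics. If
$D_{\lambda}\alpha=0$ then $\alpha-\Pi_0\alpha$ is in $B_{\lambda}$ and is killed by $\Pi_1$. This is the last
assertion. Together with the symmetric statement, it shows that $\Pi_0$ is inverse to $T$.

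Let $\eta\in\Hh_0$. Since $D_1$ is a connection, $(\omega_1-\omega_0)\wedge\eta=D_1(d^cu\wedge\eta)$ lies in
$B_1$. Hence
$$
T(\omega_0\wedge\eta)=\Pi_1(\omega_1\wedge\eta)=\omega_1\wedge T\eta .
$$
The Lefschetz decomposition of $\Hh_i$ is determined by the grading and the operator $\omega_i\wedge{}$, so $T$
respects it.

If $\eta$ has degree $n$, the difference $\eta-T\eta$ belongs to both $B_1$ and $B_{-1}$, while $\eta$ and
$T\eta$ are killed by both $D_1$ and $D_{-1}$. By \eqref{stokes},
$$
Q(T\eta,T\eta)=Q(\eta,T\eta)=Q(\eta,\eta).
$$
Apply this to each Lefschetz component and use \eqref{hodgeriemann}.
\end{proof}

\subsection{The twistor structure}
\label{twistorstr}

Now let $X$ be Stein. Let $Z(X,\Ee)$ be the linear span of the compactly supported $E$-valued $n$-forms that are
killed by $D_{\lambda}$ for at least one $\lambda\in\Gm$. This space doesn't involve any metric.

\begin{proposition}
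\label{comparison}
Let $\omega$ be an admissible metric with harmonic projection $\Pi$. For every strictly psh function $\varphi$
on $X$ and every $\alpha\in Z(X,\Ee)$,
$$
\|\Pi\alpha\|_{\omega}\leq\|\alpha\|_{dd^c\varphi}.
$$
\end{proposition}
\begin{proof}
Write $\omega=dd^c\rho$, and subtract a constant from $\rho$ so that $\alpha$ is supported in $\{\rho<0\}$. Take
$\delta$ and $\psi$ from Lemma \ref{glue}. Proposition \ref{compactchange} applies to $\omega_0=dd^c\psi$ and
$\omega_1=\omega$, and by linearity $\Pi\alpha=T\Pi_0\alpha$. Therefore
$$
\|\Pi\alpha\|_{\omega}=\|\Pi_0\alpha\|_0\leq\|\alpha\|_0=\|\alpha\|_{\delta\,dd^c\varphi}=\|\alpha\|_{dd^c\varphi}.
\qedhere
$$
\end{proof}

\begin{corollary}
\label{independence}
The seminorm $\alpha\mapsto\|\Pi\alpha\|$ on $Z(X,\Ee)$ is the same for all admissible metrics.
\end{corollary}
\begin{proof}
Let $\omega,\omega'$ be two of them, and write $\alpha=\sum\alpha_i$ with $D_{\lambda_i}\alpha_i=0$. By Lemma
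\ref{hodgetheory} there are compactly supported $\gamma_i$ such that
$\alpha'=\alpha+\sum D_{\lambda_i}\gamma_i$ is as close as we like to $\Pi'\alpha$ in the norm of $\omega'$. We
have $\Pi\alpha=\Pi\alpha'$, so Proposition \ref{comparison} gives
$\|\Pi\alpha\|_{\omega}\leq\|\alpha'\|_{\omega'}$. In the limit
$\|\Pi\alpha\|_{\omega}\leq\|\Pi'\alpha\|_{\omega'}$, and the roles of the two metrics can be exchanged.
\end{proof}

Define $\HH(X,\Ee)$ to be the Hausdorff completion of $Z(X,\Ee)$ for this seminorm. It comes with maps
$$
p_{\lambda}:H^n_c(X,\Ll^{\lambda})\rightarrow\HH(X,\Ee),
$$
and any admissible metric identifies it with the closed span of the harmonic projections. This proves the
first part of Theorem \ref{maintwistor}. In keeping with the compact case \cite{twistor}, we regard
$\HH(X,\Ee)\otimes\Oo_{\pp^1}(n)$ as a polarized pure twistor structure of weight $n$, possibly of infinite rank.

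Suppose $\Ee$ is trivial of rank $1$, and write simply $Z(X)$ and $\HH(X)$. Multiplication of $(p,q)$-forms by
$t^p$ takes $D_{\lambda}$ to $D_{t\lambda}$. It follows that $Z(X)$ is spanned by the components $\alpha^{p,q}$
of closed compactly supported $n$-forms. As $\Pi$ preserves types, we get a canonical orthogonal decomposition
$\HH(X)=\bigoplus\HH^{p,q}(X)$. The same holds for a polarized variation of Hodge structure, using the total
Hodge type.

\begin{remark}
If $X$ is affine, the usual metric of Poincar\'e type is admissible, since its potential differs from a large
multiple of $\varphi$ by terms of size $\log\log$. So $\HH(X,\Ee)$ sits inside the space of harmonic forms
studied in \cite{CKS,KK} for variations of Hodge structure and in \cite{MochizukiL2} for tame harmonic bundles.
The theorem says that the part of that space generated by compactly supported classes doesn't depend on the
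algebraic structure. We won't use those references in the proofs.
\end{remark}

\subsection{Functoriality}

\begin{proposition}
\label{functorial}
Let $f:X\rightarrow X'$ be a holomorphic map between connected Stein manifolds of dimension $n$, and let $\Ee$
be a harmonic bundle on $X'$.
\begin{enumerate}
\item If $f$ is proper of degree $d$, pullback of forms induces an operator
$\HH(X',\Ee)\rightarrow\HH(X,f^{\ast}\Ee)$ of norm at most $\sqrt{d}$.
\item If $f$ is an open embedding with Runge image, extension by zero induces an operator
$\HH(X,f^{\ast}\Ee)\rightarrow\HH(X',\Ee)$ of norm at most $1$.
\end{enumerate}
Both commute with the $p_{\lambda}$, and preserve types when $\Ee$ is trivial.
\end{proposition}
\begin{proof}
Let $\rho,\rho'$ be admissible potentials on $X,X'$. For (1), apply Proposition \ref{comparison} with
$\varphi=\rho'\circ f+\epsilon\rho$. By Lemma \ref{degenerate} we get
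$\|\Pi f^{\ast}\alpha\|\leq\sqrt{d}\,\|\alpha\|$. Adding exact forms to $\alpha$ as in Corollary
\ref{independence} replaces $\|\alpha\|$ by $\|\Pi'\alpha\|$.

For (2), let $\alpha\in Z(X,f^{\ast}\Ee)$. The holomorphic hull in $X'$ of its support is contained in $X$. By
\cite[Theorem 5.1.6]{Hormander} we may choose $\rho'$ negative on the support, with $\{\rho'\leq 3\}\subset X$.
Corollary \ref{independence} allows this choice to depend on $\alpha$. Lemma \ref{glue} then applies to $\rho'$
and $\varphi=\rho$, and the proof of Proposition \ref{comparison} gives
$\|\Pi'\alpha\|\leq\|\alpha\|_{dd^c\rho}$. Conclude by adding exact forms as before.
\end{proof}

\section{The Hodge structure of an affine variety}

\subsection{Comparison with Deligne's structure}

Here we finish the proof of Theorem \ref{maintwistor}. Let $X$ be smooth and affine, with $\kappa=dd^c\varphi$
as in subsection \ref{interior}, and fix an admissible metric $\omega=dd^c\rho$. Take $a\in H^n_c(X,\cc)$ and the
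representatives $\alpha_j$ of Lemma \ref{cutoff}. Proposition \ref{comparison} gives
$$
\|(p_1a)^{p,q}\|=\|\Pi\alpha_j^{p,q}\|_{\omega}\leq\|\alpha_j^{p,q}\|_{\kappa}
\longrightarrow\|h_a^{p,q}\|_{\kappa}.
$$
Hence $p_1$ factors through $I^n\otimes\cc=W_nH^n(X,\cc)$ and preserves types. Its image is finite-dimensional
and stable under the type decomposition, so it is all of $\HH(X)$.

By Lemma \ref{hodgetheory} and Stokes' formula, $\int p_1a\wedge p_1b$ is the intersection number of $a$ and $b$.
The form $p_1a$ is primitive, because $\omega\wedge\alpha_j=d(d^c\rho\wedge\alpha_j)$ is killed by $\Pi$. So is
$h_a$. Formula \eqref{hodgeriemann} now shows that $\|p_1a\|=\|h_a\|$, and $W_nH^n(X,\cc)\rightarrow\HH(X)$ is an
isometric isomorphism. \qed

\begin{corollary}
\label{runge}
If a smooth affine variety $X$ is biholomorphic to a Runge open subset of another one $X'$, then $W_nH^n(X)$
is a polarized Hodge substructure of $W_nH^n(X')$.
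\end{corollary}
\begin{proof}
Extension by zero is defined over $\zz$ and preserves intersection numbers. It preserves types by
Proposition \ref{functorial}.
\end{proof}

\subsection{Correspondences}

For maps, Theorem \ref{mainhodge}(1) already follows from Proposition \ref{functorial}. A correspondence can
be singular, so we run the argument on a resolution.

\begin{proof}[Proof of Theorem \ref{mainhodge}(1)]
Let $\pi,\pi'$ be the projections of $\Gamma$. They are proper maps of Stein spaces, hence finite, of degrees
$d$ and $d'$ say. Let $\kappa=dd^c\varphi$ and $\kappa'=dd^c\varphi'$ be as in subsection \ref{interior}. We claim
that for closed compactly supported $n$-forms $\alpha$ on $X$ and $\beta$ on $X'$,
\begin{equation}
\label{keybound}
\left|\int_{\Gamma}\pi^{\ast}\alpha\wedge\pi'^{\ast}\beta\right|
\leq\sqrt{dd'}\sum_{p+q=n}\|\alpha^{p,q}\|_{\kappa}\,\|\beta^{q,p}\|_{\kappa'}.
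\end{equation}

The function $\rho=\varphi'\circ\pi'-c$ is an exhaustion of $\Gamma$. Choose $c$ so that the inverse images of
the supports of $\alpha$ and $\beta$, which are compact, lie in $\{\rho<0\}$. The relatively compact set
$\{\rho<5\}$ has a resolution of singularities by finitely many blowings-up \cite{BM}. Let $Y$ be the inverse image
of $\{\rho<4\}$, and keep the notations $\rho,\pi,\pi'$ on $Y$. The resolution being projective, $Y$ has a K\"ahler
form. Adding $dd^c(-\log(4-\rho))$ we get a complete one $\widetilde{\omega}$.

Apply Lemma \ref{glue} to $\rho$ and $\varphi\circ\pi$, and for $\epsilon>0$ put
$$
\omega_0=dd^c\psi+\epsilon\widetilde{\omega},\qquad\omega_1=dd^c\rho+\epsilon\widetilde{\omega}.
$$
These satisfy the assumptions of Proposition \ref{compactchange}. Over $\{\rho<0\}$ they are equal to
$\delta\pi^{\ast}\kappa+\epsilon\widetilde{\omega}$ and $\pi'^{\ast}\kappa'+\epsilon\widetilde{\omega}$. By Lemma
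\ref{hodgetheory} and Stokes' formula,
$$
\int_Y\pi^{\ast}\alpha\wedge\pi'^{\ast}\beta
=\int_Y\Pi_1\pi^{\ast}\alpha\wedge\Pi_1\pi'^{\ast}\beta
=\int_YT\Pi_0\pi^{\ast}\alpha\wedge\Pi_1\pi'^{\ast}\beta .
$$
The operators $\Pi_0$, $\Pi_1$ and $T$ preserve types, and $T$ is an isometry. The absolute value of the integral
is therefore at most
$$
\sum_{p+q=n}\|\pi^{\ast}\alpha^{p,q}\|_0\,\|\pi'^{\ast}\beta^{q,p}\|_1 .
$$
Let $\epsilon\rightarrow 0$. Lemma \ref{degenerate} gives \eqref{keybound}.

The integral in \eqref{keybound} depends only on the classes $a$ and $b$ of $\alpha$ and $\beta$. By Lemma
\ref{cutoff}, its absolute value is at most
$$
\sqrt{dd'}\sum_{p+q=n}\|h_a^{p,q}\|\,\|h_b^{q,p}\| .
$$
It therefore descends to a rational pairing between $W_nH^n(X)$ and $W_nH^n(X')$, in which type $(p,q)$ pairs
only with type $(q,p)$. The map $\pi_{\ast}\pi'^{\ast}$ induced by $\Gamma$ is obtained from this pairing by duality
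for the intersection form of $X$, so it is a morphism of Hodge structures. A biholomorphism also preserves the
integral structures and the intersection forms.
\end{proof}

In other words, the transcendental cycle $\Gamma$ defines a Hodge class on the product of the two
compactifications. The Hodge conjecture predicts that it acts on $W_nH^n$ like an algebraic cycle.

\subsection{Singular varieties}

To treat singularities we consider a resolution, which is projective over an affine variety. Its interior
cohomology is no longer confined to the middle degree.

\begin{theorem}
\label{semiproj}
Suppose $(X,L)$ and $(X',L')$ satisfy Hypothesis \ref{hypproj}. Let $f:X\rightarrow X'$ be a biholomorphism such
that $f^{\ast}L'$ and $L$ are holomorphically isomorphic. Then $f^{\ast}:H^k_!(X')\rightarrow H^k_!(X)$ is an
isomorphism of Hodge structures for every $k$.
\end{theorem}
\begin{proof}
Identify the two complex manifolds. Use the same power of $L$ and $L'$ to construct the forms $\kappa$ on $\Xb$
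and $\kappa'$ on $\Xb{}'$. Then $\kappa=\kappa'+dd^cu$ for a smooth function $u$ on $X$.

Let $\alpha$ and $\beta$ be closed compactly supported forms of degrees $k$ and $2n-k$. Put
$\rho=\log(1+|z'|^2)-c$, with $c$ chosen so that both supports lie in $\{\rho<-1\}$. Take $t$ larger than
$1+|u|$ on the compact set $\{\rho\leq 2\}$, and define there
$$
\omega_0=\kappa'+dd^cM(u,t\rho),\qquad\omega_1=\kappa'+dd^cM(0,t\rho).
$$
Both are equal to $\kappa'+t\,dd^c\rho$ where $\rho\geq 1$. They extend by this formula to K\"ahler forms on
$\Xb{}'$ lying in the same cohomology class, so they define the same Hodge norm on $H^{\ast}(\Xb{}')$. Over
$\{\rho<-1\}$ we have $\omega_0=\kappa$ and $\omega_1=\kappa'$.

Estimate the Hodge components of $[\alpha]\in H^k(\Xb{}')$ by harmonic projection for $\omega_0$, and those of
$[\beta]$ by harmonic projection for $\omega_1$. This gives
$$
\left|\int_X\alpha\wedge\beta\right|\leq\sum_{p+q=k}\|\alpha^{p,q}\|_{\kappa}\,\|\beta^{n-p,n-q}\|_{\kappa'},
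$$
an inequality in which $c$ and $t$ no longer appear. Now apply Lemma \ref{cutoff} to $\alpha$ on $\Xb$ and to
$\beta$ on $\Xb{}'$. We find that a class of type $(p,q)$ in $H^k_!(X)$ is orthogonal to every Hodge component of
$H^{2n-k}_!(X')$ other than that of type $(n-p,n-q)$. The pairing is perfect, so the class has type $(p,q)$ in
$H^k_!(X')$.
\end{proof}

Taking $L$ and $L'$ trivial, we get a second proof of biholomorphic invariance for smooth affine varieties. It
uses Hodge theory only on compact manifolds.

\begin{proof}[Proof of Theorem \ref{mainhodge}(2)]
Let $\pi:\widetilde{X}\rightarrow X$ and $\widetilde{X}'\rightarrow X'$ be the functorial resolutions. They are
sequences of blowings-up whose construction commutes with analytification and with analytic isomorphisms
\cite{BM,Temkin}. The biholomorphism therefore lifts, matching the successive exceptional divisors. A suitable
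combination of these divisors is relatively ample on both sides. By Theorem \ref{semiproj} the lift respects the
Hodge structures on $H^n_!$.

Put $K=R\pi_{\ast}\qq[n]$, with perverse cohomology sheaves $P_i$. We have $K\cong\bigoplus P_i[-i]$, and $P_0$ is
canonically the sum of the intersection complex of $X$ and of a perverse sheaf with smaller support
\cite{BBD}. Both statements hold for mixed Hodge modules \cite{Saito}. Since $X$ is affine, a perverse sheaf has
$H^j=0$ for $j>0$ and $H^j_c=0$ for $j<0$. Hence there is a canonical inclusion
$$
H^0(X,P_0)=H^0(X,{}^p\tau_{\leq 0}K)\subset H^n(\widetilde{X}),
$$
and $H^n_!(\widetilde{X})$ is the image of $H^0_c(X,P_0)$ in $H^0(X,P_0)$. The image of $IH^n_c(X)$ in $IH^n(X)$
is thus a Hodge substructure of $H^n_!(\widetilde{X})$, singled out in a way that depends only on the analytic map
$\pi$. The lift carries it to the corresponding substructure for $X'$.
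\end{proof}

\section{Torelli theorems}

\subsection{Hypersurfaces}

Let $V\subset\pp^{n+1}$ be a smooth hypersurface, $S$ a smooth hyperplane section, and $X=V-S$. The image of
$H^n_c(X,\zz)$ in $H^n(V,\zz)$ is the kernel of restriction to $S$, which is the primitive lattice. By Theorem
\ref{mainhodge}, the complex manifold $X$ determines the polarized Hodge structure $H^n_{\rm prim}(V,\zz)$.

\begin{proof}[Proof of Corollary \ref{maintorelli}(1) and (2)]
This polarized Hodge structure determines a cubic threefold by \cite{CG}, and a cubic fourfold by
\cite{Voisin}. That proves (1).

Let $V$ be a cubic threefold and suppose $X$ is biholomorphic to a rational affine variety $X'$. We get an
isometric embedding of Hodge structures from $H^3(V,\zz)$ into $H^3(\Xb{}',\zz)$ modulo torsion. The source is
unimodular, so it is an orthogonal direct summand. The intermediate Jacobian $J(V)$ is then a factor of
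$J(\Xb{}')$ as a principally polarized abelian variety. Clemens and Griffiths \cite{CG} show that the
intermediate Jacobian of a rational threefold is a product of Jacobians of curves, that any factor of such a
product is again one, and that $J(V)$ is not. This contradiction proves (2).
\end{proof}

\subsection{Manifolds with the density property}

Let $P(x,y)$ be an irreducible polynomial defining a smooth curve $C\subset\aaaa^2$, and put
$X_P=\{uv=P(x,y)\}$. Kaliman and Kutzschebauch \cite{KalimanKutzschebauch} proved that $X_P$ has the density
property: its complete holomorphic vector fields generate a dense Lie subalgebra of all holomorphic vector fields.

\begin{proof}[Proof of Corollary \ref{maintorelli}(3)]
Choose a smooth projective compactification $S$ of $\aaaa^2$ in which the closure $\overline{C}$ of $C$ is smooth.
Let $V$ be the blowing-up of $S\times\pp^1$ along $\overline{C}\times\{0\}$, with exceptional divisor $R$. Then
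$J(V)$ is the polarized Jacobian of $\overline{C}$ \cite{CG}, and
$$
H^3(V,\zz)\stackrel{\cong}{\longrightarrow}H^3(R,\zz)\cong H^1(\overline{C},\zz).
$$
The coordinates $(x,y,u)$ identify $X_P$ with an open subset of $V$, meeting $R$ in $\{u=0\}=C\times\aaaa^1$. The
rest of $X_P$ is $\Gm\times\aaaa^2$, which has no compactly supported cohomology in degrees $\leq 4$. Therefore
$$
H^3_c(X_P,\zz)\cong H^3_c(C\times\aaaa^1,\zz)\cong H^1_c(C,\zz).
$$
This surjects onto $H^1(\overline{C},\zz)$, so $H^3_c(X_P,\zz)$ surjects onto $H^3(V,\zz)$. It follows that
$H^3_!(X_P)=H^3(V)$ as polarized integral Hodge structures. Apply Theorem \ref{mainhodge} and the Torelli theorem
for curves.
\end{proof}

For general $P$ of a fixed degree the threefolds $X_P$ are all homeomorphic, and yet they have at least as many
holomorphic moduli as plane curves of that degree. A proper holomorphic map $X_P\rightarrow X_{P'}$ is injective
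on $H^3_!$, because it multiplies intersection numbers by its degree. So it can exist only if the Jacobian of
$\overline{C}{}'$ is an isogeny factor of that of $\overline{C}$.

Large automorphism groups are also constrained.

\begin{corollary}
The group of all holomorphic automorphisms of a smooth affine variety of dimension $n$ acts on $W_nH^n$ through
a finite group.
\end{corollary}
\begin{proof}
It preserves a lattice and the positive definite Hodge metric.
\end{proof}

\subsection{The role of the hypotheses}
\label{limits}

Properness can't be dropped from Theorem \ref{mainhodge}. A Stein manifold with the density property is an Oka
manifold, so every continuous map $X_P\rightarrow X_{P'}$ is homotopic to a holomorphic one \cite{Forstneric}.
Apply this to a homeomorphism, in a case where the two Jacobians aren't isogenous.

Nor does the invariance hold for the pure part of cohomology in all degrees. We combine Serre's example with an
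affine bundle in the manner of Jouanolou \cite{Jouanolou}. Let $(C,o)$ be an elliptic curve. The affine surface
$A={\rm Sym}^2(C-o)$ is the complement of a section of self-intersection $1$ in the ruled surface
${\rm Sym}^2C\rightarrow C$. It is thus a torsor over $C$ under a line bundle $N$ of degree $-1$. Let
$M_{\rm dR}\rightarrow C$ be the moduli space of rank $1$ connections, a torsor under $\Oo_C$, and put
$$
X=A\times_CM_{\rm dR}.
$$
Since $A$ is affine, $X\cong A\times\aaaa^1$ is an affine threefold with $H^1(X)=H^1(C)$.

On the other hand, the Riemann-Hilbert correspondence identifies $M_{\rm dR}$ with the Stein manifold
$(\cc^{\ast})^2$. The torsor $X\rightarrow M_{\rm dR}$ is therefore holomorphically trivial, so $X$ is the total
space of the pullback of $N$. A line bundle on a Stein manifold is determined by its first Chern class, which here
is a generator of $H^2((\cc^{\ast})^2,\zz)$. The two generators are exchanged by permuting the coordinates. Hence the
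complex manifold $X$ is independent of $C$, while $W_1H^1(X)$ runs through the Hodge structures of all elliptic
curves.

\end{document}
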